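\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\rr}{\overline{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eb}{\overline{\varepsilon}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fx}{\mathfrak x}
\newcommand{\GL}{\mathrm{GL}}
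\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}

\title[Serre weights in every signature and for every residual image]{Serre weights for unitary groups of rank 2\\ in every signature and for every residual image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be odd, and let $G$ be an anisotropic unitary group in two variables attached to a CM extension, of arbitrary signature and quasi-split above $p$. We determine the Serre weights of every system of Hecke eigenvalues in the mod $p$ cohomology of $G$: they are the weights predicted by crystalline lifts. Kozio\l\ and Morra treated definite groups and parameters which have large image and are tame and generic at $p$. We assume nothing about the parameter, and in particular we allow Eisenstein eigensystems. The proof compares a count of Hilbert newforms with an intersection multiplicity on a deformation space. It rests on an automorphy lifting theorem which allows reducible residual representations over any totally real field.
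\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime. The weight part of Serre's conjecture asks in which irreducible mod $p$ coefficient systems a given Galois representation occurs, and predicts an answer in terms of decomposition groups at $p$. For a two-dimensional representation $\rb$ over a totally real field $L$, the conjecture goes back to \cite{BDJ}. Gee, Liu and Savitt \cite{GLS}, building on \cite{BLGG, GK, Ne}, proved it for definite quaternion algebras and Shimura curves under the Taylor--Wiles hypothesis: $\rb$ is irreducible over $L(\zeta_p)$, with one further condition if $p=5$. See also \cite{GaKu} for recent work on explicit weights for $\mathrm U(2)$. Gee, Herzig and Savitt \cite{GHS} predicted the weights of tame parameters for a wide class of unramified groups.

Kozio\l\ and Morra \cite{KM} verified that prediction for a unitary group in two variables which is not split at $p$. Their group is totally definite, the CM extension $F/L$ is unramified at all finite places, $p$ is unramified in $L$, and the places above $p$ are inert in $F$. Their parameter is semisimple and $4$-generic above $p$ and unramified elsewhere. They also require that its adjoint not cut out $\zeta_p$, and that its image contain $\GL_2(\F')$ with $|\F'|>6$.

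In this paper we remove all of these hypotheses. Our main interest is in two new directions: indefinite groups, whose cohomology can have torsion in many degrees, and reducible parameters.

Let $F/L$ be any CM extension. Let $G$ be an anisotropic unitary group in two variables for $F/L$ which is quasi-split above $p$. A \emph{parameter} $\rr$ is represented by a pair $(\rb,\chi)$, where $\rb$ is a totally odd two-dimensional mod $p$ Galois representation of $L$ and $\chi$ is a mod $p$ Hecke character of $F$ (Subsection \ref{ss:par}). Hecke eigenvalues see only the semisimplification of the global representation $\rb$, so we take $\rb$ semisimple. This places no restriction at $p$. We write $\mathrm W_{\rm mod}(\rr)$ for the set of Serre weights $V$ such that $\rr$ occurs in the cohomology of $G$ with coefficients in $V^\vee$, in some degree and at some tame level. We call $\rr$ \emph{modular} if this set is nonempty. The predicted set $\mathrm W(\rr)$ is defined by crystalline lifts (Definition \ref{df:W}).

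\begin{theo}[Subsection \ref{ss:end}]\label{thm:main}
Let $p$ be odd and let $G$ be as above.
\begin{enumerate}
\item Every system of Hecke eigenvalues in the mod $p$ cohomology of $G$ is attached to a parameter $\rr=(\rb,\chi)$ with $\rb$ semisimple.
\item If such a parameter is modular, then
\[\mathrm W_{\rm mod}(\rr)=\mathrm W(\rr).\]
\item If $\rb$ is reducible, then $\rr$ is modular if and only if $\rb$ has a local lift of discrete series type at each finite place where $G$ is not quasi-split.
\item If $\rb$ is irreducible over $L(\zeta_p)$, each weight in (2) occurs at a level which is hyperspecial at every inert place $v\nmid p$ where $G$ and $\rr$ are unramified.
\end{enumerate}
\end{theo}

Parts (2) and (4) contain the main theorem of \cite{KM}; see Remark \ref{rmk:KM}. For the group considered there, the condition in (3) is empty. We deduce Theorem \ref{thm:main} from a statement about quaternion algebras.

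\begin{theo}[Corollary \ref{cor:gal}, Theorems \ref{thm:elim} and \ref{thm:exist}]\label{thm:quat}
Let $B$ be a quaternion division algebra over $L$, split above $p$, with any ramification at infinity. Let $\rb$ be semisimple and totally odd. Then $\rb$ occurs in the cohomology of $B^\times$ in the Serre weight $\sigma$ if and only if the following hold:
\begin{itemize}
\item $\rb$ is reducible or arises from a Hilbert newform;
\item $\rb$ has a local lift of discrete series type at each finite place where $B$ ramifies;
\item $\rb$ has a crystalline local lift of weight $\sigma_v$ at each $v\mid p$.
\end{itemize}
\end{theo}

If $\rb$ has nonsolvable image and satisfies the Taylor--Wiles hypothesis, one can obtain this from \cite{GLS} and the vanishing theorems of Caraiani and Tamiozzo \cite{CT}. Neither result applies to reducible $\rb$.

For weight elimination, we use the Goren--Oort strata of \cite{TX} to move to a quaternion algebra for which the relevant cohomology lies in a single degree. For weight existence, we count. We first impose Steinberg conditions at well-chosen auxiliary places. The trace subring of the global deformation ring is then cut out, in a ring of torus invariants, by exactly the expected number of equations (Proposition \ref{prop:pres}). The resulting intersection multiplicity is additive in the reduction of the type at $p$, by the Breuil--M\'ezard formula. The number of newforms is also additive, since it is an Euler characteristic. If the two numbers agree for cuspidal types, a positivity argument shows that they always agree.

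The equality for cuspidal types comes from an automorphy lifting theorem (Theorem \ref{thm:lift}). The hardest case is $\rb=1\oplus\eb^{\,j}$. There every Taylor--Wiles prime has scalar Frobenius, so we have no bound on the ranks of the modules to be patched. Subsection \ref{ss:patch} develops a notion of support which does not need such a bound.

Several ingredients are borrowed. Patching at one-dimensional primes, combined with a connectedness theorem, is the method of Skinner and Wiles \cite{SW}; see also \cite{Pan, NT}. Thorne \cite{Th1} used Steinberg places to shrink the reducible locus. Our auxiliary places are of the kinds used in \cite{Ra, HR, Th2}. Ultrafilters in patching come from \cite{Sc}, the word ``ultraprime'' from \cite{Sw}, and the comparison of two local conditions modulo $p$ from \cite{Ta}. Pa\v{s}k\=unas \cite{Pa} used Hilbert--Samuel multiplicities to study global deformation rings at finite level. Other lifting theorems outside the Taylor--Wiles range are in \cite{KT, Th2, Th3}.

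We do not treat $p=2$, the isotropic group, or groups which are not quasi-split above $p$. Our method also adds auxiliary places to the level, so it does not give the weights at a prescribed tame level.

The paper is organized as follows. Section \ref{s:grp} relates $G$ to a quaternion algebra. Section \ref{s:wt} defines the predicted weights and chooses a family of types. Section \ref{s:def} treats deformation rings. Weight elimination is proved in Section \ref{s:glob1}, and automorphy lifting and weight existence in Section \ref{s:glob2}.

\subsection{Notation}
The coefficient field $E/\Q_p$ is finite and is enlarged when necessary. It has integers $\cO$, uniformizer $\varpi$ and residue field $\F$. For a totally real field $L$ we put $n=[L:\Q]$, and we write $S_p$ for the set of places above $p$, $\Gamma_L$ for the absolute Galois group, and $\Gamma_{L,S}$ for its largest quotient unramified outside $S$ and infinity. A finite place $v$ has a decomposition group $\Gamma_v$ and a residue field $k_v$ of order $q_v$. If $v\nmid p$, then $\phi_v\in\Gamma_v$ is an arithmetic Frobenius and $i_v\in\Gamma_v$ lifts a generator of tame inertia. The cyclotomic character $\eps$ has Hodge--Tate weight $1$. The Artin map sends uniformizers to geometric Frobenius elements.

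A \emph{newform} is a cuspidal automorphic representation $\pi$ of $\GL_2(\A_L)$ of parallel weight two, with central character of finite order. We normalize $\rho_\pi$ so that geometric Frobenius on $\rho_\pi(-1)$ has characteristic polynomial $X^2-T_vX+q_vS_v$. We use local-global compatibility for $\rho_\pi$ at all finite places, the Jacquet--Langlands correspondence, and solvable base change and descent without further comment.

Throughout, $\rb:\Gamma_L\to\GL_2(\F)$ is semisimple and totally odd, and $\psi$ denotes both $\eb^{-1}\det\rb$ and its Teichm\"uller lift. All lifts, local or global, have determinant $\psi\eps$. A newform \emph{lifts} $\rb$ if its central character is $\psi$ and $\rho_\pi$ has residual semisimplification $\rb$. The first condition can always be arranged by twisting. After a ramified extension of $E$, the representation $\rho_\pi$ has a lattice with reduction $\rb$.

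\section{Group-theoretic constructions}\label{s:grp}

\subsection{Unitary groups and quaternion algebras}
Let $G$ be the unitary group of a hermitian plane over $F$, and let $\omega$ be the quadratic character of $F/L$. The endomorphisms $b$ of the plane whose adjoint is $\tr(b)-b$ form a quaternion algebra $B$ over $L$. Every quaternion algebra split by $F$ arises in this way. The map $(b,z)\mapsto bz$ identifies the similitude group $\mathrm{GU}$ with $(B^\times\times F^\times)/L^\times$, and the similitude factor is $\Nrd(b)\mathrm N_{F/L}(z)$.

The algebra $B$ splits at a place if and only if $G$ is quasi-split there. Our hypotheses say that $B$ is a division algebra split above $p$. Let $d$ be the number of real places where $B$ splits. Fix splittings above $p$, and put
\[U_p=\prod_{v\mid p}\GL_2(\cO_{L_v}),\qquad K_p=\{bz: b\in U_p,\ z\in(\cO_F\otimes\mathbb Z_p)^\times,\ \det(b)\mathrm N_{F/L}(z)=1\}.\]
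The factor of $K_p$ at $v$ is hyperspecial if $v$ is split or inert in $F$. If $v$ ramifies, it is a special parahoric subgroup with reductive quotient $\SL_2$.

\subsection{Parameters}\label{ss:par}
A \emph{parameter} is a pair $\rr=(\rb,\chi)$, where $\chi:\A_F^\times/F^\times\to\F^\times$ is a continuous character whose restriction to $\A_L^\times$ is $\psi$. We identify it with $(\rb\otimes\mu,\chi\cdot\mu\circ\mathrm N_{F/L})$ for every character $\mu$. Its base change is
\[\mathrm{BC}(\rr)=\rb|_{\Gamma_F}\otimes(\chi^c)^{-1}.\]

These are the $C$-parameters with cyclotomic multiplier of \cite{KM}. Indeed, their group $\widetilde{\mathbf U}_2$ is the group of pairs $(b,z)$ with similitude factor $1$. Its dual group is therefore the quotient of $\GL_2\times\mathbb G_m^2$ by a central $\mathbb G_m$, and in their coordinates the quotient map is $(g,x,y)\mapsto(gy^{-1},\det(g)/xy)$. Parameters lift along this map because $H^2(\Gamma_L,\overline{\F}_p^\times)=0$.

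\begin{lem}\label{lem:twist}
If $(\rb,\chi)$ and $(\rb',\chi)$ have isomorphic base changes, then $\rb'$ is $\rb$ or $\rb\otimes\omega$.
\end{lem}
\begin{proof}
Induction gives $\rb\oplus\rb\omega\cong\rb'\oplus\rb'\omega$, and $\det\rb=\det\rb'$.
\end{proof}

\section{Predicted Serre weights and types}\label{s:wt}

\subsection{The set $\mathrm W$}\label{ss:W}
A \emph{Serre weight} is an absolutely irreducible smooth $\F$-representation of $U_p$ or of $K_p$. Let $\sigma$ be a Serre weight of $U_p$ with central character $\psi$. Then $bz\mapsto\chi(z)\sigma(b)$ defines a Serre weight $V(\sigma)$ of $K_p$. The elements $b$ that occur form a subgroup of $U_p$ of $2$-power index which contains $\prod\SL_2(\cO_{L_v})$. So every Serre weight $V$ of $K_p$ with central character $\chi$ is some $V(\sigma)$, and its induction from that subgroup to $U_p$ is $\bigoplus_{V(\sigma)\cong V}\sigma$.

\begin{df}\label{df:W}
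Write $\sigma_v=\bigotimes_{\kappa:k_v\to\F}\det^{b_\kappa}\otimes\mathrm{Sym}^{a_\kappa-b_\kappa}$ with $0\le a_\kappa-b_\kappa\le p-1$. We put $\sigma=\bigotimes\sigma_v$ in $\mathrm W(\rb)$ if each $\rb|_{\Gamma_v}$, $v\mid p$, has a crystalline lift (of any determinant) with Hodge--Tate weights $\{a_\kappa+1,b_\kappa\}$ at one embedding above each $\kappa$ and $\{1,0\}$ at the others. We set $\mathrm W(\rr)=\{V(\sigma):\sigma\in\mathrm W(\rb)\}$.
\end{df}

The set $\mathrm W(\rb)$ is compatible with twists, so $\mathrm W(\rr)$ is well defined and depends only on the local parameters above $p$. An explicit description of $\mathrm W(\rb)$ is given in \cite[\S4.1]{GLS}.

\begin{rmk}\label{rmk:KM}
In the setting of \cite{KM}, the set $\mathrm W(\rr)$ is their $\mathrm W^?(\rr)$. Their recipe reduces a Deligne--Lusztig representation modulo $p$ and applies a reflection to the highest weights. Each step commutes with restriction from $\GL_2\times\mathrm{Res}_{F/L}\mathbb G_m$ to $\widetilde{\mathbf U}_2$, whose twisting element is the restriction of $(1,0)$. For $\GL_2$ and a generic tame representation, the recipe gives $\mathrm W(\rb)$ by \cite{Di, GLS}.
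\end{rmk}

\subsection{Types}
Fix $v\mid p$. We consider inertial types $\tau$ with determinant $\psi$, and call $\tau$ \emph{cuspidal} if it extends to an irreducible representation of the Weil group. Let $\sigma(\tau)$ be the associated representation of $\GL_2(\cO_{L_v})$ \cite{He}. It occurs in a generic irreducible representation exactly when the parameter has type $\tau$ and no monodromy, and it then occurs once. Let $\overline\sigma(\tau)$ be the class of its reduction in the Grothendieck group $\mathsf G_v$ of representations with central character $\psi$.

\begin{lem}\label{lem:types}
There is a finite set $\cT_v$ of types such that:
\begin{enumerate}
\item the classes $\overline\sigma(\tau)$, $\tau\in\cT_v$, span $\mathsf G_v$;
\item for some cuspidal $\tau\in\cT_v$, every Serre weight with central character $\psi$ occurs in $\overline\sigma(\tau)$;
\item some sum $\sum_{\tau\in\cT_v}a_\tau\overline\sigma(\tau)$ with all $a_\tau>0$ lies in the span of the classes of the cuspidal members of $\cT_v$.
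\end{enumerate}
\end{lem}
\begin{proof}
Take all tame types, the type $\tau_0$ of one simple supercuspidal representation, and the types $\tau_\eta=\eta\theta\oplus\eta\theta^{-1}$. Here $\theta$ is a fixed character of order $p$ and conductor exponent $2$, and $\eta$ runs over the $m$ characters of $k_v^\times$ with square $\psi$.

Let $R$ be the class of the representation of $\GL_2(k_v)$ induced from $\psi$ on the product of the centre and the upper unipotent subgroup. The type $\sigma(\tau_0)$ is induced from a character of the product of the centre and the pro-$p$ Iwahori subgroup. So $\overline\sigma(\tau_0)=R$, which proves (2). The type $\sigma(\tau_\eta)$ is induced from the matrices which are triangular modulo the square of the maximal ideal. Inducing first to the Iwahori subgroup gives
\[\overline\sigma(\tau_\eta)=\eta\circ\det+\St\otimes\eta+R.\]
Every irreducible representation of $\GL_2(k_v)$ in characteristic zero is a tame type or a twist of $\St$. Since reduction is surjective on Grothendieck groups, (1) follows.

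Let $P$, $C$, $S$, $D$ be the reductions of the sums of the irreducible principal series, the characters, the twists of $\St$, and the cuspidal representations, all with central character $\psi$. Sum the Deligne--Lusztig characters over the characters of each of the two tori which extend $\psi$. On $p$-regular elements this gives $2P+S+C=R=2D+S-C$. Hence $P+C=D$ and $2P+\sum_\eta\overline\sigma(\tau_\eta)=(m+1)R$. Adding these relations proves (3).
\end{proof}

Let $R_v$ be the lifting ring of $\rb|_{\Gamma_v}$. Let $R_v^\tau$ be its reduced $\cO$-flat quotient for potentially Barsotti--Tate lifts of type $\tau$. It is zero or equidimensional of relative dimension $3+[L_v:\Q_p]$. We use the following purely local theorem.

\begin{theo}[{\cite[Theorem A]{GK}, \cite[\S5.5]{EG}, \cite[\S4.1]{GLS}}]\label{thm:BM}
There are effective cycles $Z_\sigma$ on $\Spec R_v/\varpi$ such that the cycle of $R_v^\tau/\varpi$ is $\sum_\sigma[\overline\sigma(\tau):\sigma]Z_\sigma$ for every $\tau$. The cycle $Z_\sigma$ is nonzero if and only if $\sigma$ satisfies the condition at $v$ in Definition \ref{df:W}.
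\end{theo}

As $p$ is odd, fixing the determinant makes no difference to this statement.

\section{Deformations}\label{s:def}

\subsection{Local rings}\label{ss:loc}
Suppose that $\rb$ and $\eb$ are trivial on $\Gamma_v$. If $v\mid p$, let $R_v^{\rm no}$ be the quotient of $R_v$ given by the closure of the non-ordinary Barsotti--Tate lifts. If $v\nmid p$, we use three quotients of relative dimension $3$:
\begin{itemize}
\item $R_v^{\rm ur}$, the ring of unramified lifts;
\item $R_v^{\St}$, the closure of the extensions of $1$ by $\eps$ in characteristic zero;
\item $R_v^\zeta$, the closure of the lifts in characteristic zero for which $i_v$ has eigenvalues $\zeta^{\pm1}$, where $\zeta$ is a fixed primitive $p$th root of unity.
\end{itemize}
Let $\Spec R_v^1$ be the reduced union of the first two. Finally, let $R^{\rm com}$ be the ring of commuting pairs in $\SL_2$ which lift $(1,1)$. Taking traceless parts identifies it with the completed ring of $2\times3$ matrices of rank at most one. It has relative dimension $4$ and geometrically normal fibres.

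\begin{lem}\label{lem:branch}
Let $R\neq0$ be a completed tensor product over $\cO$ of power series rings and rings $R_v^{\rm no}$, $R_v^{\St}$, $R_v^\zeta$, $R^{\rm com}$. Then $R$ is a domain. Let $x$ be a prime with $\dim R/x=1$. If $\varpi\in x$, assume that the universal traces on the factors $R_v^{\rm no}$ and $R_v^\zeta$ are identically $2$ modulo $x$. Then the completion of $R_x$ is a domain.
\end{lem}
\begin{proof}
Each factor has normal generic fibre. Each is also the target of a projective map which is an isomorphism on generic fibres, and whose source is $\cO$-flat with geometrically reduced special fibre. For $R^{\rm com}$ take the identity. For $R_v^{\rm no}$ take the non-ordinary part of the space of finite flat models \cite[\S2.4]{Ki}. For $R_v^{\St}$ add a stable line with trivial action on the quotient; this gives a smooth space. For $R_v^\zeta$ add a stable line on which $i_v$ acts by $\zeta$. If we then write
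\[\phi_v\mapsto\begin{pmatrix}\alpha&y\\0&\beta\end{pmatrix},\qquad i_v\mapsto\begin{pmatrix}\zeta&z\\0&\zeta^{-1}\end{pmatrix},\qquad\alpha\beta=q_v,\]
the only equation is $z(\alpha-\beta)=y(\zeta-\zeta^{-1})$.

The product of these spaces is normal. So it suffices to see that the fibres over the closed point and over $x$ are geometrically connected. The relevant representations are unipotent, so for $v\nmid p$ the fibre is a point or $\mathbb P^1$. For $v\mid p$, Imai \cite{Im} proved that the non-ordinary locus of the space of finite flat models is connected or empty for every two-dimensional representation over a finite field. Unipotent representations form a family over the affine space $H^1(\Gamma_v,\F)$. By constructibility, the same holds at every geometric point of that space.
\end{proof}

These descriptions also give the following facts from \cite[\S3]{Ta}. The rings $R_v^1/\varpi$ and $R_v^\zeta/\varpi$ define the same closed subset of $\Spec R_v$. Its two irreducible components are the special fibres of $R_v^{\rm ur}$ and $R_v^{\St}$.

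\subsection{Normalized lifts and traces}\label{ss:trace}
Fix a complex conjugation $c$ and a basis in which $\rb(c)=\mathrm{diag}(1,-1)$. A lift $\rho$ is \emph{normalized} if $\rho(c)=\mathrm{diag}(1,-1)$ and, when $\rb$ is irreducible, one fixed nonzero off-diagonal entry of $\rb$ is lifted to its Teichm\"uller representative. Let $T$ be the diagonal torus of $\mathrm{PGL}_2$ if $\rb$ is reducible, and let $T=1$ otherwise. Write $\fg=\mathrm{ad}^0\rb=\fn^+\oplus\mathfrak t\oplus\fn^-$ for the triangular decomposition.

The torus $T$ acts by conjugation on any ring $\cR$ of normalized lifts, and $\cR^T$ is the closed subring generated by traces. For irreducible $\rb$ this is Carayol's lemma. For reducible $\rb$, the diagonal entries of $\rho(\gamma)$ are $(\tr\rho(\gamma)\pm\tr\rho(\gamma c))/2$, and products of opposite off-diagonal entries can be expressed in terms of diagonal ones.

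We recall some facts about a complete Noetherian local $\cO$-algebra $A$ with an action of $T=\mathbb G_m$. The ring $A^T$ is complete and Noetherian, and $A$ is the completion of its graded subring $A^{\rm gr}$ of $T$-finite vectors. Taking invariants is exact, and $\Spec A\to\Spec A^T$ is surjective. If $x^\pm$ have weights $\pm1$, then
\begin{equation}\label{eq:torsor}
A^{\rm gr}[1/x^+x^-]=A^T[1/x^+x^-][x^+,1/x^+].
\end{equation}
So away from $x^+x^-=0$ the map $\Spec A\to\Spec A^T$ is flat and matches up irreducible components. It preserves their multiplicities and lowers their dimensions by one.

\subsection{Auxiliary places}\label{ss:aux}
Let $S\supseteq S_p$ be a finite set of finite places outside which $\rb$ is unramified. Let $\widetilde L$ be the field cut out by $\rb$ and $\eb$. A place $v\notin S$ has \emph{type $0$} if it splits completely in $\widetilde L$, and \emph{type $c$} if $\phi_v$ acts on $\widetilde L$ as $c$.

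At a place of type $0$ put $\eta_v=1$. At a place of type $c$, a choice of sign $\pm$ singles out the upper or lower triangular structure on $\rb|_{\Gamma_v}$. Let $\eta_v$ be the Teichm\"uller lift of the character on its quotient. A lift is \emph{triangular} if this structure lifts, and \emph{Steinberg} if moreover the quotient is $\eta_v$. The Steinberg condition is formally smooth of relative dimension $3$. The triangular lifting ring is reduced and flat, with two components: the unramified lifts and the Steinberg lifts. Since $q_v\equiv-1\pmod p$, the three groups $H^1(\Gamma_v,\mathfrak t)$, $H^1(\Gamma_v,\fn^\pm)$ and the two groups $H^2(\Gamma_v,\fn^\pm)$ are lines, and $H^2(\Gamma_v,\mathfrak t)=0$.

\begin{df}
A \emph{Steinberg datum} is a finite set $\Sigma=\Sigma^0\sqcup\Sigma^+\sqcup\Sigma^-$, where $\Sigma^0$ consists of places of type $0$ and $\Sigma^\pm$ of places of type $c$ with sign $\pm$. If $\rb$ is irreducible, we require $\Sigma^\pm=\emptyset$ and call every datum \emph{rich}. If $\rb$ is reducible, the datum is \emph{rich} if each $\Sigma^\pm$ is the disjoint union of:
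\begin{itemize}
\item a \emph{core}, such that no nonzero class in $H^1(\Gamma_{L,S\cup\Sigma^0},\fn^\mp(1))$ is locally trivial at all its places;
\item more than $|S|+|\Sigma^0|$ \emph{spare} places $v_1^\pm,v_2^\pm,\dots$.
\end{itemize}
\end{df}

Every $\Sigma^0$ extends to a rich datum, avoiding any set of places of density zero. Indeed, for reducible $\rb$ the degree $[\widetilde L:L]$ is prime to $p$ and $c$ acts trivially on $\fn^\mp(1)$. A nonzero class therefore takes a nonzero value on some $\gamma c$ with $\gamma\in\Gamma_{\widetilde L}$, and Chebotarev's theorem applies.

The space $H^0(\Gamma_L,\fg(1))$ lies in $\fg^{c=-1}=\fn^+\oplus\fn^-$. So there is a set $\Sigma^\flat$ of at most two further signed places of type $c$ for which local duality gives an isomorphism
\[\bigoplus_{v\in\Sigma^\flat}H^2(\Gamma_v,\fn^{\pm})\xrightarrow{\ \sim\ }H^0(\Gamma_L,\fg(1))^*.\]
We call such a set \emph{balancing}.

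\subsection{A presentation with invariant relations}
Let $\Sigma$ be rich, let $\Sigma^\flat$ be balancing or empty, and let $Q=\{w_1,w_2,\dots\}$ be a further set of at most $|\Sigma^0|$ places of type $0$. Put $\Gamma=\Gamma_{L,S\cup\Sigma\cup\Sigma^\flat\cup Q}$.

Suppose that $\rb$ is reducible. Classes with coefficients in $\fn^\mp(1)$ are automatically unramified at places of type $c$. By the definition of the core and Poitou--Tate duality, we obtain two facts.
\begin{enumerate}
\item[(a)] A class in $H^1(\Gamma,\fn^\pm)$ can be prescribed at all places of $S\cup\Sigma\cup\Sigma^\flat$ outside the core of $\Sigma^\pm$, and simultaneously on inertia at $Q$.
\item[(b)] A class in $H^2(\Gamma,\fn^\pm)$ which is locally trivial everywhere is zero.
\end{enumerate}
By (a) there are normalized cocycles $b_j^\pm$, unramified at $Q$, with $b_j^\pm(i_{v_j^\pm})=1$ and with trivial class at all the other places listed in (a). We choose them independently of $Q$.

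Let $S^\square=S\cup\Sigma^0\cup Q$ and $R^\loc=\widehat\bigotimes_{v\in S^\square}R_v$. Let $\cR^{\rm univ}$ be the ring of normalized lifts to $\Gamma$ which are Steinberg at $\Sigma^\pm$ and triangular at $\Sigma^\flat$. It is an $R^\loc$-algebra by restriction.

\begin{prop}\label{prop:pres}
If $\rb$ is reducible and $Q\ne\emptyset$, assume that $\rb$ is trivial on $\Gamma_v$ for $v\in S$ and that $b_j^\pm(\phi_{w_k})=\delta_{jk}$. Then, for suitable choices of decomposition groups, there is a $T$-equivariant isomorphism
\[\cR^{\rm univ}\cong R^\loc[[x_1,\dots,x_a]]/(f_1,\dots,f_b)\]
in which the $x_i$ are eigenvectors and the $f_i$ are $T$-invariant. If $T\ne1$, both weights $\pm1$ occur among the $x_i$. Moreover
\[a-b=\dim T-n-3|S^\square|-e,\]
where $e=0$ if $\Sigma^\flat$ is balancing and $0\le e\le2$ in general.
\end{prop}
\begin{proof}
For $v\in\Sigma^\pm$ put $\mathcal L_v=H^1(\Gamma_v,\fn^\pm)$. For $v\in\Sigma^\flat$ put $\mathcal L_v=H^1(\Gamma_v,\mathfrak t\oplus\fn^\pm)$ and $O_v=H^2(\Gamma_v,\fn^\pm)$. Elsewhere put $O_v=0$. The usual mapping fibre construction gives groups $\mathcal H^i$ and an equivariant exact sequence
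\begin{multline*}
0\to\mathcal H^1\to Z^1_{\rm norm}(\Gamma,\fg)\xrightarrow{r_1}\bigoplus_{S^\square}Z^1(\Gamma_v,\fg)\oplus\bigoplus_{\Sigma^\pm\cup\Sigma^\flat}H^1(\Gamma_v,\fg)/\mathcal L_v\\
\to\mathcal H^2\to H^2(\Gamma,\fg)\xrightarrow{r_2}\bigoplus_vH^2(\Gamma_v,\fg)/O_v.
\end{multline*}
The group $\mathcal H^1$ is the relative tangent space. Put $a=\dim\mathcal H^1$, and choose an equivariant surjection from $R^\loc[[x_1,\dots,x_a]]$ with kernel $J$.

A linear form on $J/\fm J$ defines a square-zero extension of $\cR^{\rm univ}$ over $R^\loc$. Lift the universal representation to it as a map of sets. Compare this map with the given lifts at $S^\square$, with Steinberg lifts at $\Sigma^\pm$, and with triangular maps of sets at $\Sigma^\flat$. This defines a class in $\mathcal H^2$, and the extension splits if the class vanishes. As in \cite[\S2.2]{CHT}, we get an equivariant injection $(J/\fm J)^*\hookrightarrow\mathcal H^2$. So we may take $b=\dim\mathcal H^2$.

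By the Euler characteristic formulas, $\dim Z^1_{\rm norm}-\dim H^2(\Gamma,\fg)=\dim T+2n$. The corresponding differences at $S^\square$ add up to $3|S^\square|+3n$, and those at places of type $c$ vanish. By Poitou--Tate duality, the cokernel of $r_2$ is the quotient of $H^0(\Gamma_L,\fg(1))^*$ by the $O_v$. This gives the formula for $a-b$.

It remains to show that, for reducible $\rb$, the map $r_2$ is injective and $r_1$ is surjective in weights $\pm1$. A class in the kernel of $r_2$ has its local components in the $O_v$. They vanish by reciprocity, and (b) applies. By (a) and the assumption on the $b_j^\pm(\phi_{w_k})$, the map $r_1$ is surjective modulo local coboundaries. There are no nonzero local coboundaries if $Q\neq\emptyset$.

Suppose $Q=\emptyset$, and let $S_1$ be the set of $v\in S$ such that $\Gamma_v$ acts nontrivially on $\fn^\pm$. For $v\in S_1$, the restriction $b_j^\pm|_{\Gamma_v}$ is the coboundary of a unique scalar $u_{jv}^\pm$. Conjugating $\Gamma_v$ by $i_{v_k^\pm}$ changes $u_{kv}^\pm$ by $\pm1$ and changes none of the other scalars. Any square matrix can be made invertible by changing suitable diagonal entries in this way. So we can make $(u_{jv}^\pm)_{j\le|S_1|}$ invertible for both signs, and then $r_1$ is surjective. In both cases an unused spare place gives a nonzero element of $\mathcal H^1$ of each sign.
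\end{proof}

\section{Global applications I}\label{s:glob1}

\subsection{Cohomology}
Let $\mathbb H$ be the upper half plane and $\A^\infty$ the ring of finite adeles of $L$. A level is \emph{small} if, at some place not above $p$, it is torsion free and has torsion-free image in the adjoint group. For a small level $K=K^pK_p$ put
\[X_K=G(L)\backslash\mathbb H^d\times G(\A^\infty)/K.\]
For almost all places $w$ of $F$ which are split over $L$, the usual Hecke operators $T_w^{(1)},T_w^{(2)}$ act on $H^i(X_K,V^\vee)$. The eigensystem of $\rr$ is the one for which $X^2-T_w^{(1)}X+q_wT_w^{(2)}$ is the characteristic polynomial of geometric Frobenius on $\mathrm{BC}(\rr)(-1)$. We identify eigensystems that agree at almost all places, and denote generalized eigenspaces by subscripts. Thus $V\in\mathrm W_{\rm mod}(\rr)$ means that $H^*(X_K,V^\vee)_{\rr}\ne0$ for some $K^p$.

For a small level $U=U^pU_p$ of $B^\times$, consider the compact manifold
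\[Y_U=B^\times_+\backslash\mathbb H^d\times(B\otimes\A^\infty)^\times/U\A^{\infty,\times},\]
where $B_+^\times$ consists of the elements of totally positive reduced norm. Given a representation $\sigma$ of $U\A^{\infty,\times}$ with central character $\psi$, write $H^i(B,U,\sigma)=H^i(Y_U,\sigma^\vee)$. Here all $T_v$ and $S_v$ outside a finite set act. If $v=ww^c$ splits in $F$, we let $T_w^{(1)}$ and $T_w^{(2)}$ act by $\chi(\varpi_{w^c})^{-1}T_v$ and $\chi(\varpi_{w^c})^{-2}S_v$, where $\varpi_{w^c}$ is a uniformizer. The eigensystem of $\rb$ then restricts to that of $\rr$.

The operators $T_w^{(2)}$ generate the action of the centre $\mathrm U_1(\A^\infty)$ of $G(\A^\infty)$. So an eigensystem $\fm$ for $G$ has a central character. By Chevalley's theorem on units, it extends to a character $\chi$ of $\A_F^\times/F^\times$.

\begin{lem}\label{lem:transfer}
Let $\fm$ and $V$ have central character $\chi$. The least $i$ such that $H^i(X_K,V^\vee)_\fm\neq0$ for some $K^p$ equals the least $i$ such that $H^i(B,U,\sigma)_\fm\ne0$ for some $U^p$ and some $\sigma$ with $V(\sigma)\cong V$. (Both may be infinite.)
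\end{lem}
\begin{proof}
Let $Z=(F\otimes\A^\infty)^\times$. Functions on $(B\otimes\A^\infty)^\times$ with central character $\psi$ are the same as functions on $\mathrm{GU}(\A^\infty)$ with central character $\chi$. This identification respects the Hecke operators above. The group $ZK$ is open in $\mathrm{GU}(\A^\infty)$, so it defines a manifold $Y_{ZK}$. We let $Z$ act on $V$ through $\chi$. By Hochschild--Serre, the least nonvanishing degree cannot increase when the level shrinks. So by Shapiro's lemma and Subsection \ref{ss:W}, the second number is the least $i$ such that $H^i(Y_{ZK},V^\vee)_\fm\neq0$ for some $K^p$.

The composite of $\omega$ with the similitude factor divides $Y_{ZK}$ into two open and closed parts. Totally positive elements are reduced norms. With Hasse's norm theorem, this identifies the part where the value is $1$ with $X_K/\Delta$, where
\[\Delta=\mathrm U_1(L)\backslash\mathrm U_1(\A^\infty)/(K\cap\mathrm U_1(\A^\infty))\]
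acts freely. The other part has the same description, with $K$ replaced by a conjugate under $\mathrm{GU}(L_v)$ at one inert place $v\nmid p$. The group $\Delta$ acts unipotently on $H^j(X_K,V^\vee)_\fm\otimes\chi^{-1}$. Hence Hochschild--Serre shows that $X_K$ and $X_K/\Delta$ have the same least nonvanishing degree.
\end{proof}

\subsection{Change of signature}

\begin{prop}\label{prop:GO}
Suppose that an eigensystem $\mathfrak e$ occurs in $H^*(B,U,\sigma)$, where $\sigma$ is a Serre weight. There is a division algebra $B'$, split above $p$ and ramified at all finite places where $B$ is, with the following property. If $B'$ splits at $d'$ real places, then $H^i(B',U',\sigma)_{\mathfrak e}=0$ for all small $U'$ and all $i\ne d'$, and $H^{d'}(B',U',\sigma)_{\mathfrak e}\ne0$ for some $U'$.
\end{prop}
\begin{proof}
Among the algebras with this ramification behaviour for which $\mathfrak e$ occurs in weight $\sigma$, choose $B'$ with $d'$ minimal. We may assume $d'>0$. Given $U'$, choose a large prime $\ell$ which splits completely in $L$. The Shimura variety of $B'$ has a smooth proper model at $\ell$.

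We use the Goren--Oort stratification of its geometric special fibre \cite[\S\S4--5]{TX}. For a totally split prime it takes the following form. There are $d'$ divisors, cut out by partial Hasse invariants. An intersection of $k\geq 1$ of them is the special fibre of the smooth proper Shimura variety for an algebra ramified at $k$ further real places and at $k$ places above $\ell$. These isomorphisms are equivariant for the prime-to-$\ell$ adelic action on the towers. They therefore respect the quotient by the centre and our local systems. The product of the partial Hasse invariants is a section of an ample line bundle, since a power of that bundle is a power of the Hodge line bundle on the auxiliary unitary variety. So the complement of the divisors is affine.

By minimality and smooth proper base change, $\mathfrak e$ does not occur in the cohomology of any of the intersections. Hence $H^*(B',U',\sigma)_{\mathfrak e}$ equals the $\mathfrak e$-part of the compactly supported cohomology of the complement. It vanishes below degree $d'$ by Artin's theorem. By Poincar\'e duality the same argument applies to the dual weight and eigensystem, and this gives vanishing above degree $d'$.
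\end{proof}

Say that $\rb$ is \emph{admissible} for $B$ if it satisfies the first two conditions of Theorem \ref{thm:quat}.

\begin{cor}\label{cor:gal}
Every eigensystem in $H^*(B,U,\sigma)$ is that of an admissible $\rb$.
\end{cor}
\begin{proof}
On $B'$ the localized Euler characteristic is nonzero. It is additive in $\sigma$, and $\sigma$ is the reduction of a virtual smooth representation in characteristic zero. So the eigensystem lifts to an automorphic representation of $B'^\times$. This comes from a newform, or else it is a character $\eta\circ\Nrd$. In the second case $\rb$ is the reduction of $\eta\eps\oplus\eta$, which has a twisted Steinberg lift at every $v\nmid p$.
\end{proof}

\subsection{Weight elimination}

\begin{theo}\label{thm:elim}
If $H^*(B,U,\sigma)_{\rb}\ne0$, then $\sigma\in\mathrm W(\rb)$.
\end{theo}
\begin{proof}
Take $B'$ as in Proposition \ref{prop:GO}. Choose a CM extension $F'/L$ which splits $B'$ and in which all places above $p$ split, and extend $\psi$ to a character $\chi'$ of $F'$. This gives a unitary group $G'$, a parameter $\rr'=(\rb,\chi')$ and a weight $V=V(\sigma)$. By Corollary \ref{cor:gal} and Lemma \ref{lem:twist}, the only eigensystems on $B'$ above that of $\rr'$ belong to $\rb$ and $\rb\otimes\omega_{F'/L}$. In weight $\sigma$ both occur only in degree $d'$. Apply Lemma \ref{lem:transfer} to $(\rr',V)$ and to the dual pair. It shows that, for a suitable $K$, the space $H^i(X_K,V^\vee)_{\rr'}$ for $G'$ is nonzero exactly when $i=d'$.

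Choosing a place $w$ above each $v\mid p$ identifies the level of $G'$ at $p$ with $U_p$, and $V_v$ with $\sigma_v\otimes(\chi'_{w^c})^{-1}\circ\det$. So $V$ is the reduction of a lattice in an irreducible algebraic representation. As the Euler characteristic is nonzero, $\rr'$ lifts to an automorphic representation of $G'$ of that weight which is unramified above $p$. The Galois representation attached to its base change (\cite[\S11]{Ro}, \cite[\S2.1]{BLGGT}) is a lift of $\mathrm{BC}(\rr')$ which is crystalline of weight $V_v$ at $w$. Twisting by a crystalline character gives the lift required by Definition \ref{df:W}.
\end{proof}

\section{Global applications II}\label{s:glob2}

\subsection{Setup}\label{ss:setup}
Until the end of Subsection \ref{ss:lift} we assume that every place of $S$ splits completely in $\widetilde L$. Let $h$ be a number of generators of the ideal of $\widehat\bigotimes_{v\in S}R_v$ generated by all the elements $\tr\rho(\gamma)-2$, $\gamma\in\Gamma_v$. We fix a rich Steinberg datum $\Sigma$ such that:
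\begin{enumerate}
\item[(H1)] $n+|\Sigma|$ is even and $|\Sigma^0|\ge h+4$;
\item[(H2)] the Frobenius elements above $\Sigma^0$ generate the Galois group of the maximal abelian pro-$p$ extension of $\widetilde L$ unramified outside $S$.
\end{enumerate}
Let $Q$ be a further finite set of places of type $0$. Let $\cR_Q$ be the ring of normalized lifts which are unramified outside $S\cup\Sigma\cup Q$, Steinberg at $\Sigma$, and of type $R_v^{\rm no}$ above $p$. For $*\in\{1,\zeta\}$, let $\cR_Q^*$ be the quotient obtained by imposing $R_v^*$ at all $v\in S\smallsetminus S_p$. Write $\cP_Q$ and $\cP_Q^*$ for the trace subrings. We omit $Q$ when it is empty.

\begin{theo}\label{thm:lift}
If some newform defines a point of $\cP^1$, then $\cP^1$ is finite over $\cO$ and all its $\overline E$-points come from newforms.
\end{theo}

\subsection{Auxiliary primes}
Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. Limits and the words ``most $N$'' refer to $\mathcal U$. An \emph{ultraprime} is a sequence $w=(w_N)$ of places of type $0$ outside $\Sigma$ with $q_{w_N}\to1$ in $\mathbb Z_p$. From now on $Q$ is a finite set of ultraprimes with distinct $N$th terms, and $Q_N$ is the set of these terms.

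Let $\Gamma_{Q_N}$ be the Galois group over $L$ of the maximal pro-$p$ extension of $\widetilde L$ unramified outside $S\cup\Sigma\cup Q_N$. The groups $\Gamma_{Q_N}$ and the rings $\cR_{Q_N}$, $\cP_{Q_N}$ have boundedly many generators. So their quotients by the $j$th term of the Frattini series over $\widetilde L$, or by $\fm^j$, have bounded order. The ultraproduct of these quotients is finite and is isomorphic to the $N$th one for most $N$. The inverse limit over $j$ defines $\Gamma_Q$, $\cR_Q$ and $\cP_Q=\cR_Q^T$, and similarly the starred rings.

There is a representation $\rho:\Gamma_Q\to\GL_2(\cR_Q)$ whose entries generate $\cR_Q$. Each $w\in Q$ gives commuting elements $\phi_w,i_w$. They generate a closed subgroup $\Gamma_w$ and define a map $R^{\rm com}\to\cR_Q$. Put $\Gamma_Q^0=\ker(\rb,\eps)$. By Chebotarev's theorem, every element of $\Gamma_Q^0$ is the image of $\phi_w$ for some new ultraprime $w$. We call $w$ \emph{regular} at a prime $\fp$ of $\cP_Q$ if $\tr\rho(\phi_w)^2-4\notin\fp$.

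A \emph{point} will mean a prime $\fx$ with one-dimensional quotient. A point of $\cP_Q$ lies under a point of $\cR_Q$, and so gives a representation $\rho_\fx$ over a local field. We call $\fx$ \emph{large} if $\rho_\fx$ has Zariski dense image in $\mathrm{PGL}_2$. Then every nonempty open subset of $\Gamma_Q^0$ has Zariski dense image in $\SL_2$. If $\fx$ is not large, then $\rho_\fx$ is reducible over $\widetilde L$. Indeed, a proper closed subgroup of $\mathrm{PGL}_2$ is finite, lies in a Borel subgroup, or normalizes a torus, and the image over $\widetilde L$ is pro-$p$.

\begin{lem}\label{lem:large}
Every point $\fx$ of $\cP$ is large.
\end{lem}
\begin{proof}
Otherwise, let $\theta_1,\theta_2$ be the constituents of $\rho_\fx$ over $\widetilde L$. In characteristic $p$ they are trivial at the places above $\Sigma$, hence trivial by (H2). Then all traces are algebraic over $\F$, which is impossible for a point.

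In characteristic zero they are Hodge--Tate, so they come from algebraic Hecke characters and are pure. One of them is trivial at a place above $\Sigma^0$, so it has weight zero. Its Hodge--Tate weights lie in $\{0,1\}$ and therefore all vanish. This makes $\rho_\fx$ ordinary, a contradiction.
\end{proof}

Let $\cF$ be the set of nonmaximal primes of $\cP_Q^\zeta/\varpi$ at which the trace is identically $2$ on $\Gamma_v$ for all $v\in S$. By Subsection \ref{ss:loc}, using $\cP_Q^1$ gives the same set.

\begin{lem}\label{lem:first}
Given two points of $\cP$, there is a set $Q$ of ultraprimes, regular at both, such that:
\begin{enumerate}
\item $\cF$ is connected and meets every irreducible component of $\Spec\cP_Q^\zeta$ and of $\Spec\cP_Q^1$;
\item every point in $\cF$ is large.
\end{enumerate}
\end{lem}
\begin{proof}
Enumerate $\Sigma^0$ as $v_1^0,v_2^0,\dots$. For each $j\leq|\Sigma^0|$ choose $w_j$ so that the image of $\phi_{w_j}$ in $\Gamma^0_\emptyset$ is very close to $i_{v_j^0}i_{v_j^+}i_{v_j^-}$. Omit the last two factors if $\rb$ is irreducible. By Lemma \ref{lem:large} we can make $w_j$ regular at the two given points.

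(1) Proposition \ref{prop:pres} applies to $Q_N$ for most $N$, with $\Sigma^\flat=\emptyset$. Impose the local conditions and pass to the limit. We get $\cP_Q^\zeta=A^T/(f_1,\dots,f_b)$, where $A$ is a ring as in Lemma \ref{lem:branch} of dimension $1+n+3|S^\square|+|Q|+a$. So $A^T$ is a complete local domain, and by \eqref{eq:torsor}
\[\dim A^T-b\ge|Q|-1\ge h+3.\]
The set $\cF$ is cut out in its punctured spectrum by $b+h+1\le\dim A^T-2$ equations. It is connected by Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA}. Each component of $\Spec\cP_Q^\zeta$ has dimension at least $h+3$, so it meets $\cF$. The same bound holds for $\cP_Q^1$: choose a component of each $R_v^1$.

(2) Suppose that $\fx\in\cF$ is not large, and let $\theta^{\pm1}$ be its constituents over $\widetilde L$. The character $\theta$ takes values in the $1$-units of a local field of characteristic $p$, which form a torsion-free $\mathbb Z_p$-module. It is trivial at the places above $S\cup\Sigma$. On each conjugate of $i_{w_j}$ it takes one of the values $\delta_j^{\pm1}$, where $\delta_j=\theta(i_{w_j})$.

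Let $a_k\in\widetilde L$ generate a positive power of the chosen prime above $v_k^0$. Apply Artin reciprocity to $a_k$ at level $N$ and pass to the limit. We obtain $\prod_j\delta_j^{m_{kj}}=1$. Here $m_{kj}\in\mathbb Z_p$ is a sum, with unit coefficients, of the values at $\phi_{w_j}$ of the Kummer characters of the conjugates of $a_k$. At $i_{v_j^0}i_{v_j^+}i_{v_j^-}$ all these values vanish, except that of $a_j$ itself. For $\phi_{w_j}$ close enough, the matrix $(m_{kj})$ is therefore invertible over $\Q_p$, whatever the unit coefficients. So every $\delta_j$ is $1$. Then $\theta$ is unramified everywhere, hence of finite order, hence trivial. This is impossible, as before.
\end{proof}

\begin{lem}\label{lem:selmer}
Let $\fx$ be a large point of $\cP_Q$, with $\rho_\fx$ defined over a local field $\kappa$, and put $W=\mathrm{ad}^0\rho_\fx$. One can enlarge $Q$ to $Q'$ by ultraprimes regular at $\fx$ so that the classes in $H^1(\Gamma_{Q'},W)$ which are trivial at $S\cup\Sigma\cup Q$ form a space of dimension
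\[|Q'\smallsetminus Q|-n-\sum_{v\in S\cup\Sigma\cup Q}\dim H^0(\Gamma_v,W).\]
\end{lem}
\begin{proof}
Let $\xi$ represent a nonzero class in the finite-dimensional space $H^1(\Gamma_Q,W(1))$. Its restriction to $\Gamma_Q^0$ is nonzero because $W$ has no invariants under that group. By Carayol's lemma, the corresponding first-order deformation of $\rho_\fx|_{\Gamma_Q^0}$ changes the trace. That is, $\tr(\xi(\gamma)\rho_\fx(\gamma))$ is not identically zero on $\Gamma_Q^0$.

Consider the Zariski closure of the image of $\Gamma^0_Q$ under $(\xi,\rho_\fx)$ in $\mathfrak{sl}_2\rtimes\SL_2$. Each of its components maps onto $\SL_2$. So there is $\gamma\in\Gamma_Q^0$ for which this trace is nonzero and $\rho_\fx(\gamma)$ has distinct eigenvalues. The trace vanishes for coboundaries. Hence $\xi$ is nontrivial at an ultraprime with Frobenius $\gamma$. After adding finitely many of these, no nonzero class in $H^1(\Gamma_{Q'},W(1))$ is trivial at all of $Q'\smallsetminus Q$.

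The lemma is now the Greenberg--Wiles formula, in which each new ultraprime contributes $1$ and each real place $-1$. To justify the formula over $\kappa$, apply it to a lattice modulo the $m$th power of a uniformizer, for most $N$. Each group of cocycles with local trivializations that occurs is the solution set of a fixed linear system over $\cO_\kappa$ in finitely many unknowns. So each length in the formula is $m$ times the corresponding dimension, up to a bounded error.
\end{proof}

\subsection{Patching}\label{ss:patch}
Let $D$ be the totally definite quaternion algebra ramified exactly at the finite places $\Sigma$. The places of $\Sigma^0$ split in $L(\zeta_p)$, so $D^\times/L^\times$ has no element of order $p$. Let $\Delta_N$ be the largest $p$-quotient of $\prod_{w\in Q_N}k_w^\times$. Consider the $\cO$-valued forms of weight two on $D^\times$ with central character $\psi$ and the following level:
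\begin{itemize}
\item at $v\in\Sigma$, the group $D_v^\times$ acts by $\eta_v\circ\Nrd$;
\item at $v\in S\smallsetminus S_p$, the Iwahori subgroup acts by the character of the ratio of its diagonal entries which corresponds to $i_v\mapsto*$;
\item at $Q_N$, the level is the kernel of the map from the Iwahori subgroups to $\Delta_N$ given by this ratio;
\item elsewhere, including above $p$, the level is maximal.
\end{itemize}
Let $M_N^*$ be the dual of the summand which belongs to $\rb$ and on which every $T_v$, $v\mid p$, is topologically nilpotent. No one-dimensional automorphic representation contributes to it. It is a $\cP^*_{Q_N}$-module which is free over $\cO[\Delta_N]$, and its coinvariants are the module at Iwahori level. The element $s_w=\tr\rho(i_w)-2$ acts as $\delta_w+\delta_w^{-1}-2$, where $\delta_w$ generates the factor of $\Delta_N$ at $w$. Finally, $M_N^1/\varpi\cong M_N^\zeta/\varpi$.

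For a finitely generated $\cP_Q^*$-module $Z$ put
\[\Phi(Z)=\varprojlim_j\prod_{\mathcal U}\Hom_{\cP^*_{Q_N}}(M_N^*,Z/\fm^jZ),\qquad\supp_Q^*=\{\fp:\Phi(\cP_Q^*/\fp)\neq0\},\]
where $\prod_{\mathcal U}$ is the ultraproduct. For $Q=\emptyset$ this is the usual support. The sets $\supp_Q^1$ and $\supp_Q^\zeta$ contain the same primes of characteristic $p$.

\begin{prop}\label{prop:supp}
Let $\fp$ be a prime of $\cP_Q^*$.
\begin{enumerate}
\item The set $\supp_Q^*$ is stable under specialization.
\item If $Q'\supseteq Q$ and the new ultraprimes are regular at $\fp$, then $\fp\in\supp_Q^*$ if and only if $\fp\in\supp_{Q'}^*$.
\item Suppose that $\fp\in\supp_Q^*$ and that all irreducible components of $\Spec\cP_Q^*$ through $\fp$ have dimension at most $1+|Q|$. Then one of them has dimension $1+|Q|$ and lies in $\supp_Q^*$.
\end{enumerate}
\end{prop}
\begin{proof}
We drop the stars.

(1) A nonzero $\varphi\in\Phi(\cP_Q/\fp)$ has as image a nonzero ideal $J$. By the Artin--Rees lemma, $\varphi\in\Phi(J)$. For $\fq\supseteq\fp$, compose $\varphi$ with a nonzero map $J\to\cP_Q/\fq$.

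(2) We may assume $Q'=Q\cup\{w\}$. Put $Z=\cP_Q/\fp$. Since $s_w$ kills $Z$, every $\varphi$ at level $Q'$ is killed by $(\delta_w-1)^2$. So a nonzero $\varphi$ exists if and only if one exists for the modules $M_N^{\rm Iw}$ of Iwahori level at $w_N$.

The degeneracy and trace maps between $M_N^{\oplus2}$ and $M_N^{\rm Iw}$ have composite $\left(\begin{smallmatrix}1+q&T\\T&1+q\end{smallmatrix}\right)$, where $q=q_{w_N}$ and $T=T_{w_N}$. Multiply one of them by the adjugate matrix. Both composites then equal $(1+q)^2-\tr\rho(\phi_{w_N})^2$, as one checks separately on old and new forms. The limit of this element is not in $\fp$, so it acts injectively on the groups $\Phi(Z)$ at both levels. Thus one group vanishes if and only if the other does.

(3) Put $\Lambda=\cO[[s_w:w\in Q]]$. Choose surjections of $\Lambda$-algebras $P=\Lambda[[X_1,\dots,X_g]]\to\cP_{Q_N}$, and let $I$ be the kernel of their limit $P\to\cP_Q$. For each $j$ and most $N$, the module $M_N/\fm_\Lambda^jM_N$ is free over $\Lambda/\fm_\Lambda^j$. Each $X_i$ acts in two ways on $\Hom_\Lambda(M_N,P/\fm_P^j)$. Let $C_{N,j}$ be the cohomological Koszul complex of the differences, and put
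\[C=\varprojlim_j\prod_{\mathcal U}C_{N,j}.\]
Its terms lie in degrees $0,\dots,g$. They are flat over $P$, being limits of compatible systems of free $P/\fm_P^j$-modules. For finitely generated $Z$ we have $H^0(C\otimes_PZ)=\Phi(Z)$. It follows that a prime $\fq\supseteq I$ lies in $\supp_Q$ if and only if $H^0(C\otimes k(\fq))\ne0$.

The two actions of $P$ on $C_{N,j}$ are homotopic, compatibly in $j$. Every element of $I$ is a limit of elements that kill $M_N$. Hence $I$ kills $H^*(C)$. By hypothesis $IP_\fp$ has height at least $g$, so it contains a regular sequence of length $g$. As $C_\fp$ is a complex of flat modules in nonnegative degrees, $C_\fp\simeq R\Gamma_I(C_\fp)$ has no cohomology below degree $g$. So $C_\fp$ is a flat resolution of length $g$ of $H=H^g(C_\fp)$. Moreover $H\neq0$, because $\fp\in\supp_Q$.

Let $\fq$ be an associated prime of $H$. Then $I\subseteq\fq\subseteq\fp$, so $\fq$ has height $g'\ge g$. The Koszul complex of a regular system of parameters of $P_\fq$ gives
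\[\mathrm{Tor}_{g'}(H_\fq,k(\fq))=\Hom(k(\fq),H_\fq)\ne0.\]
So $g'=g$ and $H^0(C\otimes k(\fq))\ne0$. Thus $\fq\in\supp_Q$ and $\dim P/\fq=1+|Q|$. We conclude by (1).
\end{proof}

\subsection{Automorphy lifting}\label{ss:lift}

\begin{prop}\label{prop:open}
Let $\fx\in\supp_Q^\zeta$ be a large point which has characteristic zero or lies in $\cF$. Then every component of $\Spec\cP_Q^\zeta$ through $\fx$ lies in $\supp_Q^\zeta$. If $\fx\in\cF$, then every component of $\Spec\cP_Q^1$ through $\fx$ lies in $\supp_Q^1$.
\end{prop}
\begin{proof}
Take $Q'$ as in Lemma \ref{lem:selmer}. The new ultraprimes are regular at every prime contained in $\fx$. By Proposition \ref{prop:supp}(1) and (2), it suffices to prove the assertions for $Q'$.

Put $S'=S\cup\Sigma\cup Q$. Let $R^*$ be the completed tensor product of the local rings at $S'$, with $R^{\rm com}$ at $Q$. It is equidimensional of dimension $1+n+3|S'|+|Q|$. Adjoin to $\cR^*_{Q'}$ the $3|S'|$ coordinates of one formal element of $\SL_2$ for each $v\in S'$. Conjugating the local restrictions by these elements makes the resulting ring an $R^*$-algebra. Choose a point $x$ of it above $\fx$, at which the new variables vanish. After enlarging $E$, its residue field $\kappa$ is $E$ or $\F((u))$. In the second case, adjoin to both rings a power series variable which is sent to $u$. Let $\widehat R^*\to\widehat\cR^*$ be the map of completed local rings at $x$. Both have residue field $\kappa$.

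A relative tangent vector is determined by a normalized cocycle in $W$ together with trivializations at $S'$. The normalized coboundaries form a space of dimension $\dim T$. By Lemma \ref{lem:selmer} we get a surjection
\begin{equation}\label{eq:surj}
\widehat R^*[[y_1,\dots,y_k]]\twoheadrightarrow\widehat\cR^*,\qquad k=|Q'\smallsetminus Q|-n+\dim T.
\end{equation}
We choose the $y_i$ before imposing the condition $*$, so that they are the same in both cases. Since $\rho_\fx$ is irreducible, \eqref{eq:torsor} shows that $\widehat\cR^*$ is faithfully flat over $(\cP^*_{Q'})_\fx$. We have
\[\dim R^*+k=(1+|Q'|)+\dim T+3|S'|.\]
So every component of $\Spec\cP_{Q'}^*$ through $\fx$ has dimension at most $1+|Q'|$. A component of that dimension pulls back to a union of components of the source of \eqref{eq:surj}.

For $*=\zeta$ the source is a domain by Lemma \ref{lem:branch}. Proposition \ref{prop:supp}(3) then shows that \eqref{eq:surj} is an isomorphism, and that the unique component through $\fx$ lies in $\supp^\zeta_{Q'}$.

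Now let $\fx\in\cF$ and $*=1$. Comparison with the case $*=\zeta$ shows that \eqref{eq:surj} is bijective on primes of characteristic $p$, and that all of these map into $\supp_{Q'}^1$. By Lemma \ref{lem:branch}, a component $Y$ of the source is determined by a choice of $R_v^{\rm ur}$ or $R_v^{\St}$ at each $v\in S\smallsetminus S_p$. So a generic point $y$ of its special fibre lies on no other component. Apply Proposition \ref{prop:supp}(3) to the image of $y$. It gives a component of dimension $1+|Q'|$ inside $\supp^1_{Q'}$ whose pullback passes through $y$. That pullback must contain $Y$. As $Y$ was arbitrary, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
For $Q=\emptyset$ we have $M^1\ne0$ by hypothesis, and hence $M^\zeta\ne0$. Let $\fx_0$ be a point in the support of $M^\zeta$, and let $\fx$ be any point of $\cP^1$. Choose $Q$ for these two points by Lemma \ref{lem:first}.

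Then $\fx_0\in\supp^\zeta_Q$ by Proposition \ref{prop:supp}(2). By Proposition \ref{prop:open} a whole component of $\Spec\cP_Q^\zeta$ lies in $\supp^\zeta_Q$, so $\supp^\zeta_Q$ meets $\cF$. By the same proposition, it contains each irreducible component of $\cF$ that it meets. Since $\cF$ is connected, $\cF\subseteq\supp_Q^\zeta$.

A component of $\Spec\cP_Q^1$ through $\fx$ contains a point of $\cF$, so it lies in $\supp_Q^1$. By Proposition \ref{prop:supp}(2), the point $\fx$ is in the support of $M^1$ at the level with $Q=\emptyset$. Thus every point of $\cP^1$ comes from a newform. In particular there is none of characteristic $p$, so $\cP^1$ is finite over $\cO$.
\end{proof}

\subsection{Level raising and base change}
We now drop the assumptions of Subsection \ref{ss:setup}. The next lemma is Ribet's level raising argument, with non-ordinarity in place of irreducibility of $\rb$.

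\begin{lem}\label{lem:raise}
Suppose that $n$ is even and that $\rb$ lifts to a newform which is unramified and non-ordinary above $p$. There is a finite set $S_1$ with the following property. For every Steinberg datum $\Sigma$ disjoint from $S_1$, there is such a newform which is unramified outside $S_1\cup\Sigma$ and is $\St\otimes\eta_v$ at each $v\in\Sigma$.
\end{lem}
\begin{proof}
Let $M\ne0$ be the non-ordinary $\rb$-part of a space of integral forms on a definite algebra. We take the level small and maximal above $p$, and allow coefficients in a lattice in a type away from $p$. Let $v$ be a new place of type $0$, or a new signed place of type $c$. Write $\eta=\eta_v(\phi_v)=\pm1$. Let $M'$ be the part of the corresponding space of Iwahori level at $v$ on which the Atkin--Lehner involution $\mathsf w$ acts by $-\eta$. Define $\alpha:M\to M'$ by $\alpha f=f-\eta\mathsf wf$, and let $\beta:M'\to M$ be the trace. Then $\beta\alpha=1+q_v-\eta T_v$, which is topologically nilpotent.

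The map $\alpha$ is injective modulo $\varpi$. Indeed, an element of its kernel is invariant under $\SL_2(L_v)$, so it factors through the reduced norm by strong approximation. The Hecke operators above $p$ act invertibly on such functions, so the element is zero. The same argument for the dual space shows that $\beta$ is surjective. Hence $\alpha$ is not surjective, and $M'$ has larger rank than $M$. This produces a newform which is $\St\otimes\eta_v$ at $v$.

Apply this first at one place $v_*$ of type $c$, on the algebra split at all finite places. Let $\Theta$ be a cuspidal representation of $\GL_2(k_{v_*})$ attached to a character of order $p$. Its reduction is that of $\St-1$. So the multiplicity of $\Theta$ equals that of the forms which are special at $v_*$, and it is positive.

Now raise the level at the places of $\Sigma$ one at a time. At each step use the algebra ramified at the places already treated, with the characters $\eta_v\circ\Nrd$ there. Let it ramify at $v_*$ as well when parity requires this, and keep the supercuspidal type at $v_*$.
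\end{proof}

Put $\cT=\prod_{v\mid p}\cT_v$, and call $\tau\in\cT$ cuspidal if all its components are. For $v\in S\smallsetminus S_p$, let $t_v$ run over inertial types with monodromy. Let $R_v^{t_v}$ be the closure of the union of the components of $\Spec R_v[1/p]$ whose generic type is $t_v$. It is zero or of relative dimension $3$. A point whose parameter corresponds to a generic representation lies on only one component, and has the type of that component \cite[\S1.3]{BLGGT}.

Fix a balancing set $\Sigma^\flat$. Given a rich datum $\Sigma$, take $\cR^{\rm univ}$ with $Q=\emptyset$. Impose $R_v^{\tau_v}$ above $p$, $R_v^{t_v}$ at $S\smallsetminus S_p$, and $R_v^{\St}$ at $\Sigma^0$. Let $\cP_{t,\tau}$ be the trace subring of the result.

\begin{prop}\label{prop:cusp}
Suppose that $\rb$ is reducible or lifts to a newform. There is a rich datum $\Sigma$, with $\Sigma^0$ nonempty and split in any given quadratic extension, such that for all $t$ and all cuspidal $\tau\in\cT$ the ring $\cP_{t,\tau}$ is finite over $\cO$ and its $\overline E$-points come from newforms.
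\end{prop}
\begin{proof}
If $\rb$ is irreducible, put $L_0=L$. If $\rb=\chi_1\oplus\chi_2$, then $\chi_1/\chi_2$ cuts out a CM field. Let $L_0$ be its maximal totally real subfield. Over $L_0$ the representation $\rb$ is induced from that CM field, so it lifts to a CM newform. In both cases we have a newform over $L_0$.

Choose a finite set $X$ of places outside $S\cup\Sigma^\flat$ and the level of this form. If $\rb$ is irreducible, let their Frobenius elements meet every conjugacy class in the image of $\rb$. Otherwise take places of type $c$ which detect all classes in $H^1(\Gamma_{L,S},\fn^\pm(1))$; these split in $L_0$. All extensions below are totally real, Galois and solvable over $L$, and split at $X$. All auxiliary places avoid $X$.

Pass to an extension of even degree, and transfer the form to the definite algebra split at all finite places. By exactness at small level and Lemma \ref{lem:types}(2), there is a congruent newform which is supercuspidal above $p$. Over a further extension $L_1$ it becomes unramified above $p$. It is non-ordinary there, since a potentially ordinary representation has a reducible Weil--Deligne representation. Let $S_1$ be given by Lemma \ref{lem:raise} over $L_1$.

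Choose $L'\supseteq L_1$ of even degree over $L$, and let $S'$ be the set of its places above $S\cup\Sigma^\flat\cup S_1$. We arrange that, at the places of $S'$, the representations $\rb$ and $\eb$ become trivial, the types in $\cT$ become trivial, and all local lifts away from $p$ become unipotent on inertia. Now choose a datum $\Sigma$ for $L$, consisting of places split in $L'$, such that the set $\Sigma'$ above it is rich for $(L',S')$ and satisfies (H1) and (H2). We choose $\Sigma^0$ first and $\Sigma^\pm$ afterwards. Splitting in a quadratic extension is compatible with (H2) because $p$ is odd.

After adding spare places, $\Sigma$ is rich for $L$ too. Indeed, a class over $L$ which is trivial below the core of $\Sigma'$ vanishes over $L'$. It is then trivial at $\Sigma^0\cup X$, so it is zero.

By Lemma \ref{lem:raise} and base change, Theorem \ref{thm:lift} applies over $L'$. For cuspidal $\tau$, restriction gives a map $\cP^1_{L'}\to\cP_{t,\tau}$. This map is finite, because traces that are constant on a subgroup of finite index are algebraic over $\F$ on the whole group. So $\cP_{t,\tau}$ is finite over $\cO$, and its $\overline E$-points are modular by solvable descent.
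\end{proof}

\subsection{Weight existence}

\begin{theo}\label{thm:exist}
If $\rb$ is admissible for $B$ and $\sigma\in\mathrm W(\rb)$, then $H^*(B,U,\sigma)_{\rb}\ne0$ for some $U$.
\end{theo}
\begin{proof}
Let $S$ contain the places where $B$ ramifies and one further place. For $v\in S\smallsetminus S_p$ choose a compact open subgroup $U_v\subseteq B_v^\times$ and a character $\theta_v$ of $U_v$, of order prime to $p$, which agrees with $\psi$ on the centre. Take the level small, and maximal outside $S$. Let $m(t)$ be the multiplicity of $\bigotimes\theta_v$ in the transfer to $B$ of a generic representation of type $t$, or $0$ if there is no transfer. It depends only on $t$. By admissibility we can make these choices so that $m(t)>0$ for some $t$ with all $R_v^{t_v}\neq0$.

Take $\Sigma$ from Proposition \ref{prop:cusp}. For $\tau\in\cT$ put
\[N(\tau)=\sum_tm(t)\cdot\#\{\text{newforms which define a point of }\cP_{t,\tau}\}.\]

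\emph{Step 1: $N(\tau)$ is an additive function of $\overline\sigma(\tau)$.} For $v\in\Sigma\cup\Sigma^\flat$, let $a(\pi_v)$ be the dimension of the Iwahori invariants on which $\mathsf w$ acts by $-\eta_v(\phi_v)$. Let $a_0(\pi_v)$ be the dimension of the spherical vectors. On generic representations with trivial central character, $a$ is the indicator function of the unramified ones together with $\St\otimes\eta_v$, and $a-a_0$ is the indicator function of $\St\otimes\eta_v$. On one-dimensional representations, $a-a_0$ vanishes except at $\eta_v\circ\det$.

Form the alternating sum of $\rb$-localized Euler characteristics of $B^\times$, with coefficients $\sigma(\tau)\otimes\bigotimes\theta_v$, which realizes $a-a_0$ at $\Sigma$ and $a$ at $\Sigma^\flat$. By Matsushima's formula it equals $(-2)^dN(\tau)$ plus the contributions of characters $\eta\circ\Nrd$. Such a character belongs to $\rb$ only if $\rb$ is the reduction of $\eta\eps\oplus\eta$. In that case $\Sigma^+$ and $\Sigma^-$ are nonempty, and $\eta$ differs from $\eta_v$ at the places of one of them. So characters contribute zero.

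Euler characteristics are additive and are unchanged by reduction. Hence
\[N(\tau)=\sum_\sigma[\overline\sigma(\tau):\sigma]\,\nu(\sigma),\]
where $(-2)^d\nu(\sigma)$ is the same alternating sum with $\sigma$ in place of $\sigma(\tau)$. It suffices to prove that $\nu(\sigma)\ne0$ for $\sigma\in\mathrm W(\rb)$.

\emph{Step 2: the Galois count.} By Proposition \ref{prop:pres} we have $\cP_{t,\tau}=A_{t,\tau}^T/(f_1,\dots,f_b)$, with the same $f_i$ for all $t$ and $\tau$. Here $A_{t,\tau}$ is the power series ring in $a$ variables over the product of the local rings. Since $\Sigma^\flat$ is balancing, the $\cO$-flat ring $A_{t,\tau}^T$ is zero or equidimensional of dimension $1+b$.

By Theorem \ref{thm:BM} and Lemma \ref{lem:types}(2), the special fibre of each $R_v^{\tau_v}$ is contained, as a set, in that for one cuspidal type. So Proposition \ref{prop:cusp} implies that $\cP_{t,\tau}$ is finite over $\cO$ for every $\tau\in\cT$. Thus $f_1,\dots,f_b$ is a system of parameters of $A_{t,\tau}^T/\varpi$. Let $e_t(\tau)$ be its Hilbert--Samuel multiplicity, and put $e(\tau)=\sum_tm(t)e_t(\tau)$.

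Multiplicity is additive on cycles and positive on nonzero effective cycles. By \eqref{eq:torsor}, applied to two of the variables $x_i$, the cycle of $A_{t,\tau}^T/\varpi$ corresponds to that of $A_{t,\tau}/\varpi$. Theorem \ref{thm:BM} therefore gives
\[e(\tau)=\sum_\sigma[\overline\sigma(\tau):\sigma]\,\mu(\sigma),\qquad\text{with }\mu(\sigma)>0\text{ for all }\sigma\in\mathrm W(\rb).\]

\emph{Step 3: comparison.} The number $e_t(\tau)$ is the Euler characteristic of the Koszul complex of the $f_i$ on $A_{t,\tau}^T/\varpi$. By flatness it equals the Euler characteristic over $E$ on $A_{t,\tau}^T[1/p]$. So it counts the $\overline E$-points of $\cP_{t,\tau}$ with positive multiplicities, and a reduced point has multiplicity one. In particular $e(\tau)\ge N(\tau)$.

Let $\tau$ be cuspidal. Then every $\overline E$-point comes from a newform $\pi$, which is not CM because it is special at $\Sigma^0$. For such $\pi$, Newton and Thorne proved that $H^1_f(L,\mathrm{ad}^0\rho_\pi)=0$ \cite[\S5]{NT}. Since $\rho_\pi$ is irreducible, the tangent space of $\cP_{t,\tau}[1/p]$ at $\pi$ embeds in $H^1_g(L,\mathrm{ad}^0\rho_\pi)$. This group equals $H^1_f$ because the local components of $\pi$ are generic. So all the points are reduced, and $e(\tau)=N(\tau)$.

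Thus $e-N$ is additive in $\overline\sigma(\tau)$, nonnegative on $\cT$, and zero on cuspidal types. The tensor product over $v\mid p$ of the sums in Lemma \ref{lem:types}(3) shows that it vanishes on all of $\cT$. By Lemma \ref{lem:types}(1), we get $\nu=\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:end}
Part (1) follows from Lemma \ref{lem:transfer} and Corollary \ref{cor:gal}. By these results and Lemma \ref{lem:twist}, a weight $V$ lies in $\mathrm W_{\rm mod}(\rr)$ if and only if $\rb$ or $\rb\otimes\omega$ occurs on $B$ in a weight $\sigma$ with $V(\sigma)\cong V$. The pairs $(\rb,\chi)$ and $(\rb\otimes\omega,\chi)$ define the same parameter. So Corollary \ref{cor:gal} and Theorems \ref{thm:elim} and \ref{thm:exist} show that $\mathrm W_{\rm mod}(\rr)$ equals $\mathrm W(\rr)$ if $\rb$ is admissible, and is empty otherwise. The set $\mathrm W(\rb)$ is never empty \cite{GLS}. This proves (2) and (3).

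In the situation of (4), the sets $\Sigma^\pm$ and $\Sigma^\flat$ are empty. We take $\Sigma^0$, and the place used to make the level small, to be split in $F$. Let $v\nmid p$ be an inert place where $G$ and $\rr$ are unramified. There is a character $\mu_v$ such that $\rb\otimes\mu_v^{-1}$ and $\chi\cdot(\mu_v\circ\mathrm N_{F/L})^{-1}$ are unramified at $v$. In the proof of Theorem \ref{thm:exist}, take $U_v=\GL_2(\cO_{L_v})$ and let $\theta_v$ be the Teichm\"uller lift of $\mu_v\circ\det$. The character $bz\mapsto\mu_v(\det b)\chi(z)$ is trivial on the hyperspecial subgroup of $G(L_v)$. The proof of Lemma \ref{lem:transfer} then produces each weight at a level which is hyperspecial at all these places. \qed

\end{document}
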